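# Gamma conjecture II for flag manifolds and Grassmann bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Gamma conjecture II, the refined Dubrovin conjecture, for all partial flag manifolds of type A and for the complete flag manifolds of types B, C, D and $G_2$. We show that the conjecture passes from a variety to any Grassmann bundle over it whose quantum cohomology converges. For every $G/P$, in all Lie types, we prove its K-theoretic form. In particular, the Stokes matrices of $G/P$ are integral.

## 1. Introduction

Dubrovin [D] conjectured that the monodromy data of a semisimple quantum cohomology come from a full exceptional collection. The precise form is Gamma conjecture II ("Gamma II") of Galkin, Golyshev and Iritani [GGI]; see also [CDG].

**Known results.** Gamma II has been proved for:

- projective spaces and Grassmannians [GGI, CDG];
- quadrics [HK];
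- toric Fano manifolds [FZ], after the K-theoretic form in [I2];
- del Pezzo surfaces [HKLSu];
- Milnor hypersurfaces, which include $Fl(1,n-1;n)$ [HKLSo], and one further fourfold [Q].

For general $G/P$, Chow proved the mirror theorem [C1] and Gamma conjecture I [C2]. Li, Liu, Yu and Zhang proved that its big quantum cohomology converges and is generically semisimple [LLYZ].

For projective bundles, Iritani and Koto [IK] decomposed the formal quantum D-module. They left open the comparison with Orlov's decomposition [IK, Remark 1.11]. Shen and Shoemaker [SS] treated the specialization in which only curves in the fibres are counted.

**New results.**

**Theorem A.** *Gamma II holds for:*

1. *every partial flag manifold $Fl(n_1,\dots,n_k;n)$, with a mutation of Kapranov's collection;*
2. *the manifolds of isotropic flags $U_1\subset\dots\subset U_k$, $\dim U_j=j$, in a symplectic or orthogonal space, and in particular $G/B$ of types B, C and D;*
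3. *$G_2/B$.*

**Theorem B.** *Let $X$ be a smooth projective variety satisfying Gamma II, and let $V$ be any vector bundle on $X$. If the quantum cohomology of $Y=Gr(k,V)$ converges, then it is generically semisimple and $Y$ satisfies Gamma II.*

Convergence is a hypothesis of the conjecture itself. It is known for Fano manifolds whose cohomology is generated by divisors [I1]. So Theorem B covers, for example, every Fano projective bundle over a toric Fano manifold or a del Pezzo surface. Milnor hypersurfaces are a special case.

**Theorem C.** *For every simple group $G$ and parabolic subgroup $P$, the asymptotic classes of $G/P$ form a $\mathbb Z$-basis of $K(G/P)$. Hence the Stokes matrix is the integral Euler matrix of this basis, and the central connection matrix is given by $\widehat\Gamma\cdot\mathrm{Ch}$ of this basis.*

For general $G/P$, we do not prove that this basis lifts to an exceptional collection.

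**Method.** We use the main idea of Joe and Kim [JK]. Equivariant parameters $\lambda$ enter a mirror integral only through a logarithmic term of the phase. The large radius limit of the integral then produces Gamma functions, while its stationary phase expansion stays regular at $\lambda=0$. They used this to identify Givental's $R$-matrix.

We apply the idea to the *fibre* of a bundle, with $\lambda$ specialized to the Chern roots of the bundle. As the quantum parameter of the fibre tends to infinity, stationary phase in the fibre turns flat sections of the total space into flat sections of the base. An invariant cone argument transfers this limit to the Stokes data.

## 2. Growth flags

Varieties are smooth and projective, with cohomology spanned by algebraic classes. We write $\deg$ for complex degree, $\mathbf i=\sqrt{-1}$, $K(X)$ for topological K-theory modulo torsion, and $\chi$ for the Euler form.

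Quantum cohomology *converges* if $\sum_{\beta,n}e^{\tau\cdot\beta}\langle s,\dots,s\rangle_\beta/n!$, expanded in the coordinates of $s\in H^*(X)$, converges absolutely for some $\tau\in H^2(X)$ and all small $s$.

Let $\mathfrak E$ be the Euler field and $\mu=\deg-\frac12\dim X$. Flat sections satisfy
$$\partial_\alpha Z=-z^{-1}\alpha\star Z,\qquad z\partial_zZ=(z^{-1}\mathfrak E\star-\mu)Z .$$
They are the sections
$$Z_X(A)=(2\pi)^{-\dim X/2}L_X(\tau,z)\,z^{-\mu}z^{c_1(X)}\,\widehat\Gamma_X\,\mathrm{Ch}(A),\qquad A\in K(X)_{\mathbb C}.$$
Here $L_X\sim e^{-\tau/z}$ is the descendant fundamental solution and $\mathrm{Ch}=\sum_p(2\pi\mathbf i)^p\mathrm{ch}_p$ [I2]. For $\tau\in H^2(X)$ and a line bundle $\mathcal L$,
$$Z(A\otimes\mathcal L)(\tau,z)=Z(A)(\tau-2\pi\mathbf i\,c_1(\mathcal L),z),\tag{1}$$
$$Z(A)(\tau-(\log\varepsilon)c_1(X),z)=\varepsilon^{\mu}Z(A)(\tau,\varepsilon z).\tag{2}$$

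Suppose $\mathfrak E\star_\tau$ has distinct eigenvalues $u_a$, with normalized idempotents $\Psi_a$. A phase $\phi$ is *admissible* if the numbers $\mathrm{Im}(e^{-\mathbf i\phi}u_a)$ are distinct. There is then a unique *asymptotic basis* $(A_a)$ of $K(X)_{\mathbb C}$ with
$$e^{u_a/z}Z(A_a)\to\Psi_a\qquad(z\to0,\ |\arg z-\phi|\le\pi/2).$$

We use the following facts from [GGI, §§2, 4].

- The basis is locally constant in admissible pairs $(\tau,\phi)$. Across walls it changes by mutations.
- Ordered by decreasing $\mathrm{Im}(e^{-\mathbf i\phi}u_a)$, it satisfies $\chi(A_a,A_a)=1$ and $\chi(A_a,A_b)=0$ for $a>b$. This Gram matrix is the Stokes matrix.
- The bases for $\phi$ and $\phi-\pi$ are dual under $\chi$.

**Gamma II** says that the ordered asymptotic basis consists of the classes of a full exceptional collection. If this holds at one pair $(\tau,\phi)$, it holds at all of them, with mutated collections.

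Call $\tau$ *regular* if the numbers $\mathrm{Re}\,u_a$ are distinct. At such a point take $\phi=-\pi/2$, and put
$$\mathrm{Fil}_a=\mathrm{span}\{A_b:\mathrm{Re}\,u_b\ge\mathrm{Re}\,u_a\},\qquad \mathrm{Fil}_a^+=\mathrm{span}\{A_b:\mathrm{Re}\,u_b>\mathrm{Re}\,u_a\}.$$
Thus $A\in\mathrm{Fil}_a$ exactly when $e^{u_a/z}Z(A)$ is bounded as $z\to0^+$.

A basis $(B_a)$ is *adapted* if $B_a\in\mathrm{Fil}_a$ for all $a$. In that case $e^{u_a/z}Z(B_a)$ tends to a nonzero multiple of $\Psi_a$ as $z\to0^+$.

**Lemma 1.** *Let $\tau$ be regular, with $\mathrm{Re}\,u_1>\dots>\mathrm{Re}\,u_N$.*

*(a) Suppose $B_a\in\mathrm{Fil}_a$ for $a\le m$, with $\chi(B_a,B_a)=1$ and $\chi(B_a,B_b)=0$ for $a>b$. Then $B_a=\pm A_a$ for $a\le m$.*

*(b) Suppose the objects of a full exceptional collection, listed in any order, form an adapted basis. Then Gamma II holds for a mutation of that collection, up to shifts.*

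*Proof.* (a) The classes $B_1,\dots,B_a$ are independent, so they span $\mathrm{Fil}_a$. Both $A_a$ and $B_a$ span the line $\{A\in\mathrm{Fil}_a:\chi(A,\mathrm{Fil}_{a-1})=0\}$, and both have square $1$.

(b) Let $E_1,\dots,E_N$ be the adapted listing. The category $\mathcal A_a$ generated by $E_1,\dots,E_a$ is generated by an exceptional subcollection. Mutating $E_a$ to the right end of this subcollection gives an exceptional object $E'_a$ with $\mathcal A_a=\langle\mathcal A_{a-1},E_a'\rangle$. Doing this for $a=N,\dots,1$ produces a full exceptional collection $(E'_1,\dots,E'_N)$. Apply (a), and fix the signs by shifts. ∎

**Lemma 2.** *Let $y'=-Uy+x^{-1}Wy$, where $U$ is diagonal and the real parts of its entries differ by at least $g>0$. Suppose $|y_a(x_0)|^2>\sum_{b\ne a}|y_b(x_0)|^2$ at some $x_0>2\|W\|/g$. Then $y$ is not $O(e^{-(\mathrm{Re}\,U_a+g)x})$ as $x\to+\infty$.*

*Proof.* Put $c=\mathrm{Re}\,U_a+g/2$ and
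$$Q(x)=e^{2cx}\Big(\sum_{\mathrm{Re}\,U_b<c}|y_b|^2-\sum_{\mathrm{Re}\,U_b>c}|y_b|^2\Big).$$
Then $Q(x_0)>0$, and $Q'\ge(g-2\|W\|/x)e^{2cx}|y|^2\ge0$ for $x\ge x_0$. The stated bound would force $Q\to0$. ∎

## 3. Bundles of flag varieties

Let $F$ be a flag variety of a connected semisimple group $G_F$. Let $\pi:Y\to X$ be the $F$-bundle associated with a principal $G_F$-bundle.

Choose a graded linear section $\gamma\mapsto\tilde\gamma$ of $H^*_{G_F}(F)\to H^*(F)$. It is unique on $H^2$, because $H^2_{G_F}(\mathrm{pt})=0$. Equivariant classes define classes on $Y$, and we identify
$$H^*(X)\otimes H^*(F)=H^*(Y),\qquad b\otimes\gamma=\pi^*b\cdot\tilde\gamma .$$
Then $\mu_Y=\mu_X+\mu_F$ and $c_\pi:=c_1(T_\pi)=1\otimes c_1(F)$.

Fix $t\in H^2(F)$ such that $(H^*(F),\star_t)$ is semisimple. Let $e_i$ be its idempotents, $\Psi^F_i$ their normalizations, and $p_i$ the corresponding eigenvalues of $c_1(F)\star_t$. The $p_i$ need not be distinct.

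### Seidel elements

Take a $G_F$-bundle on $\mathbb P^1$. Count sections $\beta$ of the associated $F$-bundle virtually, with weight $e^{\tilde t\cdot\beta}$, and evaluate them at one point. This gives the Seidel element $S\in H^*(F)$.

By [Se] and [MS, Chapters 11–12], $S$ depends only on the class of the bundle in $\pi_1(G_F)$, and it defines a homomorphism from this finite group to the units of $\star_t$. The weighted count of sections with constraints $\gamma_1,\dots,\gamma_n$ over $n$ fixed points is $(S\star\gamma_1\star\dots\star\gamma_n,1)$.

Composing with the characteristic map $H_2(X,\mathbb Z)\to\pi_1(G_F)$ gives elements
$$S_d=\sum_i\omega_i(d)\,e_i ,$$
where each $\omega_i$ is a character of $H_2(X,\mathbb Z)$ of finite order.

The next lemma is a variant of Hyvrier's product formula [Hy] and of the Leung–Li filtration [LL].

**Lemma 3.** *Let $n\ge3$, let $b_k,\gamma_k$ be homogeneous classes, and put $m=\mathrm{vdim}\,\overline M_{0,n}(X,d)-\sum\deg b_k$. If $m<0$, then $\langle b_1\otimes\gamma_1,\dots,b_n\otimes\gamma_n\rangle_\beta=0$ whenever $\pi_*\beta=d$. If $m=0$, then*
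$$\sum_{\pi_*\beta=d}e^{\tilde t\cdot\beta}\langle b_1\otimes\gamma_1,\dots,b_n\otimes\gamma_n\rangle^Y_\beta=\langle b_1,\dots,b_n\rangle^X_d\,(S_d\star\gamma_1\star\dots\star\gamma_n,1).$$

*Proof.* A stable map to $Y$ consists of a stable map $f:C\to X$, a contraction $C'\to C$ of pointed genus zero curves, and a stable lift $C'\to f^*Y$.

The choice of $C'\to C$ is flat of relative dimension zero, as in [B], and it does not change $H^\bullet(f^*T_X)$. The choice of lift has a relative perfect obstruction theory given by $H^\bullet(C',T_\pi)$. The sequence $0\to T_\pi\to T_Y\to\pi^*T_X\to0$ makes these obstruction theories compatible. By functoriality [Ma], the virtual class for $Y$ is the pull-back of the virtual class for $X$ through these two steps.

The invariant is therefore the integral of $\prod\mathrm{ev}_k^*\tilde\gamma_k$ over the pull-back of the $m$-dimensional cycle
$$\prod\mathrm{ev}_k^*b_k\cap[\overline M_{0,n}(X,d)]^{\rm vir}.$$
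This cycle vanishes if $m<0$. If $m=0$, it has degree $\langle b_1,\dots,b_n\rangle_d$, and each of its points contributes the virtual count of sections of $f^*Y\to C$.

That count is invariant under deformation of the pointed curve together with its $G_F$-bundle. Such deformations are unobstructed, so we may smooth $C$ to $\mathbb P^1$. There the count is $(S_d\star\gamma_1\star\dots\star\gamma_n,1)$. ∎

### Vertical sections

Let $L^v$ be the part of $L_Y$ that comes from classes with $\pi_*\beta=0$. It is $H^*(X)$-linear, and it is induced by the $G_F$-equivariant fundamental solution of $F$. For $E\in K(Y)_{\mathbb C}$ put
$$\mathcal V_E(w)=(2\pi)^{-\dim F/2}\,w^{\mu_X}L^v(\tilde t,w)\,w^{-\mu_Y}w^{c_\pi}\,\widehat\Gamma(T_\pi)\,\mathrm{Ch}(E).$$
This is $H^*(X)$-linear in $\mathrm{Ch}(E)$.

If $\mathrm{Ch}(E)$ comes from an equivariant class on $F$, then $\mathcal V_E$ has a simple description. Take the equivariant flat section of that class and set $\lambda=wa$. Expand its coordinates in the basis $\tilde\gamma$ as power series in $a$, and evaluate the resulting invariant polynomials on the principal bundle. Only finitely many terms survive. So limits as $w\to0^+$ may be computed with numerical $a$, provided they are uniform near $a=0$.

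**Definition.** A class $E$ is *stationary at $i$* if there are $\kappa\in\mathbb C^\times$ and $\delta\in H^2(X,\mathbb R)$ such that
$$\omega_i(d)=e^{2\pi\mathbf i\,\delta\cdot d}\ \text{ for all }d,\qquad \lim_{w\to0^+}e^{p_i/w}\,\mathcal V_E(w)=\kappa\,e^{-2\pi\mathbf i\delta}\otimes\Psi_i^F .$$

**Theorem 4.** *Suppose that $QH(Y)$ converges and that $QH(X)$ converges and is generically semisimple. For each $i$ let $E_i$ be stationary at $i$. Then there are regular points $\tau_i$ of $X$ and a regular point $\tau$ of $Y$ with the following property.*

*If $(B_{ij})_j$ is an adapted basis at $\tau_i$ for each $i$, then $(E_i\cdot\pi^*B_{ij})_{i,j}$ is an adapted basis at $\tau$. The real parts of the corresponding eigenvalues are ordered lexicographically by $(\mathrm{Re}\,p_i,\ \mathrm{Re}\,u_j(\tau_i))$.*

## 4. Proof of Theorem 4

Let $\kappa_i,\delta_i$ be the data attached to $E_i$.

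**Step 1: rescaling.** Choose an ample integral class $H$ on $X$ such that $c_\pi+\pi^*H$ is ample. The potential of $Y$ converges at $\tilde t-R(c_\pi+\pi^*H)$ for large $R$. By the dimension axiom, adding $Rc_1(Y)$ preserves convergence. Hence the potential converges near $\tilde t+\pi^*\tau_X$ for some $\tau_X\in H^2(X)$.

Put $G_\varepsilon(b\otimes\gamma)=\varepsilon^{\deg\gamma}\,b\otimes\gamma$. For $0<\varepsilon\le1$ and small $s\in H^*(Y)$ define
$$\tau(\varepsilon)=\tilde t-(\log\varepsilon)c_\pi+\pi^*\tau_X+G_\varepsilon s,$$
$$(\alpha,\alpha')_\varepsilon=\varepsilon^{-\dim F}(G_\varepsilon\alpha,G_\varepsilon\alpha'),\qquad \alpha\star_\varepsilon\alpha'=G_\varepsilon^{-1}(G_\varepsilon\alpha\star_{\tau(\varepsilon)}G_\varepsilon\alpha').$$
The pairing is polynomial in $\varepsilon$. At $\varepsilon=0$ it is the product of the Poincaré pairings of $X$ and $F$.

In the series for $(\alpha\star_\varepsilon\alpha',\alpha'')_\varepsilon$, an invariant with insertions $b_k\otimes\gamma_k$ carries $\varepsilon$ to the power
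$$\sum\deg\gamma_k-\dim F-c_\pi\cdot\beta .$$
By the dimension axiom, this is the integer $m$ of Lemma 3. So only nonnegative powers occur, and the series is dominated termwise by its value at $\varepsilon=1$. Therefore $\tau(\varepsilon)$ lies in the domain of convergence, and $\star_\varepsilon$ extends holomorphically to $\varepsilon=0$.

Write $s=\sum s_i\otimes e_i$. The case $m=0$ of Lemma 3 gives
$$(H^*(Y),\star_0)=\bigoplus_i\,(H^*(X),\star_{\tau_i})\otimes e_i,\qquad \tau_i=\tau_X+2\pi\mathbf i\delta_i+s_i.\tag{3}$$

Canonical coordinates are local coordinates at semisimple points. We may therefore fix $s$ so that all the numbers $\mathrm{Re}\,u_j(\tau_i)$ are distinct. For small $\varepsilon$, the product $\star_\varepsilon$ is then semisimple. Its normalized idempotents $\Psi_{ij}(\varepsilon)$ are holomorphic in $\varepsilon$, with $\Psi_{ij}(0)=\Psi_j(\tau_i)\otimes\Psi_i^F$.

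The vector $G_\varepsilon^{-1}\mathfrak E$ equals $\varepsilon^{-1}(1\otimes c_1(F))$ plus a term independent of $\varepsilon$. So the eigenvalues of $\mathfrak E\star_{\tau(\varepsilon)}$ are
$$U_{ij}(\varepsilon)=p_i/\varepsilon+v_{ij}(\varepsilon),\tag{4}$$
with $v_{ij}$ holomorphic at $0$.

**Step 2: limits of flat sections.** First set $s=0$ and replace $\tau_X$ by $\tau_X+(\log q)H$, with $|q|\le1$. The connection of $\star_\varepsilon$ in the $q$-direction has a logarithmic pole at $q=0$. Its residue is the nilpotent operator $z^{-1}H\cup$. It therefore has a unique fundamental solution of the form
$$(1+O(q))\,e^{-(\tau_X+H\log q)/z},$$
and this solution is holomorphic in $\varepsilon$ near $0$ and in $z\in\mathbb C^\times$.

Evaluate it at $q=1$ and transport it along the segment from $0$ to $s$. Call the result $N_\varepsilon(z)$. Uniqueness and (3) give
$$L_Y(\tau(\varepsilon),z)=G_\varepsilon N_\varepsilon G_\varepsilon^{-1}\,L^v(\tilde t-(\log\varepsilon)c_\pi,z),\qquad N_0=\bigoplus_iL_X(\tau_i,z)\,e^{2\pi\mathbf i\delta_i/z}.$$

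The homogeneity (2) also holds for $L^vz^{-\mu_Y}z^{c_\pi}$, with $c_\pi$ in place of $c_1$. Since $\widehat\Gamma_Y=\widehat\Gamma(T_\pi)\,\pi^*\widehat\Gamma_X$, we obtain the exact formula
$$\varepsilon^{-\mu_F}Z_Y(E\cdot\pi^*A)(\tau(\varepsilon),z)=N_\varepsilon\,z^{-\mu_X}\Big((2\pi)^{-\dim X/2}z^{c_1(X)}\widehat\Gamma_X\,\mathrm{Ch}(A)\cdot\mathcal V_E(\varepsilon z)\Big).$$

Now take $E=E_i$. Because $e^{2\pi\mathbf i\delta_i/z}z^{-\mu_X}=z^{-\mu_X}e^{2\pi\mathbf i\delta_i}$, the two factors involving $\delta_i$ cancel in the limit. Thus, locally uniformly in $z>0$,
$$\lim_{\varepsilon\to0^+}e^{p_i/(\varepsilon z)}\,\varepsilon^{-\mu_F}Z_Y(E_i\cdot\pi^*A)(\tau(\varepsilon),z)=\kappa_i\,Z_X(A)(\tau_i,z)\otimes\Psi_i^F.\tag{5}$$

**Step 3: the eigenvalues.** Put $x=1/z$. Let $y$ be the coordinate vector of $\varepsilon^{-\mu_F}Z_Y$ in the basis $\Psi_{ij}(\varepsilon)$. It satisfies
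$$y'=-U(\varepsilon)y+x^{-1}W(\varepsilon)y,\tag{6}$$
where $W(\varepsilon)$, the matrix of $\mu_Y$, is holomorphic at $0$. Since $\mu_F$ is skew-adjoint, the $(i,i)$ block of $W(0)$ is the matrix of $\mu_X$.

Write the $(i,j)$ equation of (6) in integral form for $e^{p_ix/\varepsilon}y$, and pass to the limit using (5). We get the $j$-th flatness equation for $Z_X(A)(\tau_i,1/x)$, with $v_{ij}(0)$ in place of $u_j(\tau_i)$. As $A$ is arbitrary, $v_{ij}(0)=u_j(\tau_i)$.

By (4), there are $\varepsilon_0,g>0$ such that for $0<\varepsilon<\varepsilon_0$ the numbers $\mathrm{Re}\,U_{ij}$ are in the stated lexicographic order and differ by at least $g$. So $\tau(\varepsilon)$ is regular. The subspaces $\mathrm{Fil}_{ij}\subset K(Y)_{\mathbb C}$ are independent of $\varepsilon$ in this range, because the asymptotic basis is locally constant.

**Step 4: the growth flag.** Let $A=\sum c_{ij}E_i\cdot\pi^*B_{ij}$ be a nontrivial combination, and let $y$ be its solution of (6). Let $a=(i_0,j_0)$ be the lexicographically smallest index with $c_a\ne0$, and put $p=\mathrm{Re}\,p_{i_0}$. We claim that $A\notin\mathrm{Fil}_a^+$.

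By (5), $e^{px/\varepsilon}|y_{ij}(x)|$ has a limit as $\varepsilon\to0^+$. The limit is zero if $\mathrm{Re}\,p_i\neq p$. Otherwise it is
$$|\kappa_i|\cdot\Big|\Big(Z_X\big(\textstyle\sum_lc_{il}B_{il}\big)(\tau_i,1/x),\ \Psi_j(\tau_i)\Big)\Big| .$$
Multiply these limits by $e^{x\,\mathrm{Re}\,u_{j_0}(\tau_{i_0})}$ and let $x\to\infty$. Since the bases $(B_{ij})_j$ are adapted, the one with index $a$ tends to a nonzero number and all others tend to zero.

We can therefore choose first a large $x_0$, and then a small $\varepsilon$, such that
$$x_0>2\|W(\varepsilon)\|/g,\qquad |y_a(x_0)|^2>\sum_{b\ne a}|y_b(x_0)|^2 .$$
Lemma 2 proves the claim for this $\varepsilon$, and hence for all $\varepsilon<\varepsilon_0$.

In particular $A\ne0$, so the classes $E_i\cdot\pi^*B_{ij}$ form a basis. The claim also shows that each $\mathrm{Fil}_a^+$ is contained in the span of the basis elements of index greater than $a$. The two spaces have the same dimension, so they are equal. Hence the basis is adapted. ∎

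## 5. Grassmannian fibres and Theorem B

We use equivariant mirror integrals in Mellin–Barnes form. Suppose the list $(a_l)$ has $\nu\ge2$ more entries than the list $(b_l)$. Put
$$I_\rho=\frac1{2\pi\mathbf i}\int(w\sigma)^\rho\,\frac{\prod\Gamma(\sigma+a_l)}{\prod\Gamma(\sigma+b_l)}\,(\xi/w)^{-\nu\sigma}\,d\sigma ,$$
where the contour encloses the poles of the numerator. For $|\arg\xi|\le\pi$ and $w\to0^+$,
$$I_\rho\sim(2\pi)^{(\nu-1)/2}\,\nu^{-1/2}\,\xi^\rho\,(\xi/w)^{\frac{1-\nu}2+\sum a_l-\sum b_l}\,e^{-\nu\xi/w},\tag{7}$$
locally uniformly in the parameters. For $\rho=0$ this is Barnes' expansion of the Meijer function, valid for $|\arg\xi|<\pi+\pi/\nu$ [Lu, §5.7]. Differentiating gives the case of integers $\rho>0$.

**Projective space.** Let $\mathbb C^m$ have weights $\lambda_l$ with sum zero, and let $h=c_1(\mathcal O(1))$. At the point $t\,h$, the equivariant $J$-function of $\mathbb P^{m-1}$ is [Gi]
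$$J=e^{th/z}\sum_{d\ge0}\frac{e^{dt}}{\prod_l\prod_{c=1}^d(h+\lambda_l+cz)} .$$
Moreover $L^{-1}h^\rho=(z\partial_t)^\rho J$ for $\rho<m$, and $L(z)$ is adjoint to $L(-z)^{-1}$.

For real $j$ with $|j|\le m/2$, let $P_j(w)$ be the equivariant flat section of $\mathcal O$ at $t=-2\pi\mathbf ij$ and $\lambda=wa$. Write the equivariant integral as a sum of residues in $\sigma=h/w$, and use $\Gamma(1+y)/\prod_{c=0}^d(y-c)=\Gamma(y-d)$. This gives
$$(h^\rho,P_j)=(2\pi w)^{(1-m)/2}I_\rho,\qquad \nu=m,\quad \xi=\xi_j:=e^{-2\pi\mathbf ij/m}.$$
Since $\sum a_l=0$, formula (7) shows that $e^{m\xi_j/w}P_j$ has a nonzero limit independent of $a$. The limit is a multiple of the idempotent on which $h=\xi_j$.

**Grassmannians.** Let $Y=Gr(k,V)$ with $\mathrm{rk}\,V=m$ and tautological subbundle $\mathcal U$. Take $G_F=PGL_m$ and $t=0$.

Fix $m$ consecutive elements of $\frac{k-1}2+\mathbb Z$ in $[-m/2,m/2]$. For a subset $\mathsf J=\{j_1>\dots>j_k\}$ of them, let $E_{\mathsf J}$ be the Schur functor of $\mathcal U^\vee$ with highest weight $(j_b-\frac{k+1}2+b)_{b=1}^k$. Up to a common power of $\det\mathcal U$, these are Kapranov's bundles [Ka].

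The same subsets index the idempotents of $QH(F)$. On $e_{\mathsf J}$, the Chern classes of $\mathcal U^\vee$ act by the elementary symmetric functions of $\xi_{j_1},\dots,\xi_{j_k}$ [GGI, §6].

**Proposition 5.** *The class $E_{\mathsf J}$ is stationary at $\mathsf J$.*

*Proof.* We use the Satake argument of [GGI, §6] in its equivariant form; compare [CV]. Let $x_1,\dots,x_k$ be the $SL_m$-equivariant Chern roots of $\mathcal U^\vee$, and let $\Delta=\prod_{b<c}(x_b-x_c)$. The map $f\mapsto f\Delta$ identifies the equivariant cohomology of $F$ with the $k$-th exterior power of that of $\mathbb P^{m-1}$.

By the equivariant quantum Chevalley formula [Mi], this map identifies the quantum connection at $q$ with the exterior power of the connection at $(-1)^{k-1}q$. It respects $\mu$ and $c_1$.

The reflection formula gives
$$\widehat\Gamma_F=\prod_{b,l}\Gamma(1+x_b+\lambda_l)\,\prod_{b<c}\frac{\sin\pi(x_b-x_c)}{\pi(x_b-x_c)} .$$
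By Weyl's character formula,
$$\widehat\Gamma_F\,\mathrm{Ch}(E_{\mathsf J})\,\Delta=(2\pi\mathbf i)^{-k(k-1)/2}\det\Big(e^{2\pi\mathbf ij_cx_b}\prod_l\Gamma(1+x_b+\lambda_l)\Big)_{b,c}.$$
As $e^{-2\pi\mathbf ij_c}=(-1)^{k-1}$, the equivariant flat section of $E_{\mathsf J}$ is a constant times $P_{j_1}\wedge\dots\wedge P_{j_k}$. After multiplication by $e^{p_{\mathsf J}/w}$, it tends to a nonzero multiple of $e_{\mathsf J}$ that is independent of $a$.

On $Y$, the Chern roots of $\mathcal U^\vee$ are $x_b-c_1(V)/m$. So $\mathrm{Ch}(E_{\mathsf J})$ is $e^{-2\pi\mathbf i\delta}$ times the equivariant class, where
$$\delta=(j_1+\dots+j_k)\,c_1(V)/m .$$
This gives the required limit.

It remains to compute $\omega_{\mathsf J}$. Consider $Gr(k,\mathcal O(-1)\oplus\mathcal O^{m-1})\to\mathbb P^1$. Sections have $\deg\mathcal U\le0$ and expected dimension $\dim F-k-m\deg\mathcal U$. If $\deg\mathcal U<0$, this exceeds $\dim F$ and the contribution vanishes. The sections of degree zero are unobstructed and form $Gr(k,m-1)$, whose class is $c_k(\mathcal U^\vee)$. Hence
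$$\omega_{\mathsf J}(d)=(\xi_{j_1}\cdots\xi_{j_k})^{-c_1(V)\cdot d}=e^{2\pi\mathbf i\,\delta\cdot d}.\qquad∎$$

**Proof of Theorem B.** We use the following result of Samokhin [Sa]. If vector bundles $E_i$ on $Y$ restrict to a full exceptional collection on every fibre of a smooth projective morphism $\pi:Y\to X$, then the categories $E_i\otimes\pi^*D^b(X)$ form a semiorthogonal decomposition of $D^b(Y)$.

Apply Theorem 4 with the bundles of Proposition 5. By Gamma II for $X$, each $(B_{ij})_j$ can be taken to be a full exceptional collection. Then the objects $E_i\otimes\pi^*B_{ij}$ form a full exceptional collection whose classes are adapted. Lemma 1(b) finishes the proof. ∎

## 6. Quadric fibres and Theorem A

Let $X$ be a manifold of isotropic flags $U_1\subset\dots\subset U_k=U$ in an orthogonal space. Let $Y$ be the bundle of isotropic lines $\ell\subset V=U^\perp/U$, with fibre the quadric $Q^n$. Assume $n\ge3$. Take $G_F=SO_{n+2}$ and $t=0$, and put $r=\lfloor n/2\rfloor$ and $h=c_1(\ell^\vee)$.

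Consider the line bundles $\ell^{-j}$ for $-n/2<j\le n/2$, together with the one or two homogeneous spinor bundles
$$(\det U\otimes\ell)^{1/2}\otimes\mathrm{Spin}^{(\pm)}(\ell^\perp/\ell).$$
On each fibre they form Kapranov's full exceptional collection [Ka].

**Proposition 6.** *These bundles are stationary, one at each idempotent of $QH(Q^n)$.*

The nonequivariant asymptotics of these bundles are due to Hu and Ke [HK].

*Proof.* **The algebra.** We have $h^{\star(n+1)}=4h$ and $h^{\star n}=2[\mathrm{pt}]+2$. There are $n$ idempotents on which $h=\xi_j:=4^{1/n}e^{-2\pi\mathbf ij/n}$. The remaining factor has unit $f=1-h^{\star n}/4$, and $h=0$ on it. For odd $n$ this factor has dimension one.

For even $n$ it also contains the Euler class $\eta$ of $\ell^\perp/\ell$. The symmetry exchanging the two rulings shows that $\eta\star\eta$ is a multiple of $f$. Since $(f,1)=-\frac12$ and $(\eta,\eta)=2(-1)^r$, the last two idempotents have $\eta=\pm2\mathbf i^{r+1}$.

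**The Seidel element.** Take $V=\mathcal O(1)\oplus\mathcal O(-1)\oplus\mathcal O^n$ on $\mathbb P^1$. Sections have expected dimension $n(1-\deg\ell)$. The section $\ell=\mathcal O(1)$ contributes $[\mathrm{pt}]$. Stable sections of degree zero lie in the hyperplane section $\mathcal O(1)^\perp$, so they contribute zero. Negative degrees contribute zero by dimension.

Thus $S=[\mathrm{pt}]$, which acts by $1$ where $h\neq0$ and by $-1$ where $h=0$. On $X$ we have $w_2(V)=c_1(U)\bmod2$. So we may take $\delta=0$ for the line bundles and $\delta=-c_1(U)/2$ for the spinor bundles.

**Residue formulas.** Write the weights $a_l$ as $\pm\alpha_1,\dots,\pm\alpha_{r+1}$, together with $0$ if $n$ is odd. The Chern character of each bundle is $e^{-2\pi\mathbf i\delta}\psi(h)$ for a function $\psi$ of period one. For $\ell^{-j}$ it is $\psi(\sigma)=e^{2\pi\mathbf ij\sigma}$. For the spinor bundles, restriction to the fixed points gives $\psi=\psi_0$ if $n$ is odd and $\psi=\frac12(\psi_0\pm\psi_1)$ if $n$ is even, where
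$$\psi_0=e^{-\pi\mathbf i\sigma}\,\frac{\prod_l2\cos\pi\alpha_l}{2\cos\pi\sigma},\qquad \psi_1=e^{-\pi\mathbf i\sigma}\,\frac{\prod_l2\mathbf i\sin\pi\alpha_l}{2\mathbf i\sin\pi\sigma}.$$

The $J$-function of $Q^n$ is that of $\mathbb P^{n+1}$ with the extra numerator $\prod_{c=1}^{2d}(2h+cz)$ [Gi]. The computation of §5 gives, for $0\le\rho\le n$,
$$(h^{\star\rho},\mathcal V)=(2\pi w)^{-n/2}R_\rho[\psi],$$
$$R_\rho[\psi]=\sum_{l,\ d\ge0}\ \operatorname*{Res}_{\sigma=-a_l-d}\ (w\sigma)^\rho\,\frac{\prod_{l'}\Gamma(\sigma+a_{l'})}{\Gamma(2\sigma)}\,w^{n\sigma}\psi(\sigma).$$
Here $\mathcal V$ is the equivariant flat section with Chern character $\psi(h)$, and $a$ is small and generic.

For even $n$, the equivariant product $h\star\eta$ has degree $r+1<n$, so it has no quantum correction. Up to sign it is the Euler class of $V$. Integrating $z\partial_tL^{-1}\eta=L^{-1}(h\star\eta)$ termwise gives
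$$(\eta,\mathcal V)=\pm(2\pi w)^{-r}\,w^{r+1}\alpha_1\cdots\alpha_{r+1}\,R_{-1}[\psi].$$

**Line bundles.** By the duplication formula, $R_\rho=2\sqrt\pi\,I_\rho$ with $\nu=n$, $(b_l)=(0,\frac12)$ and $\xi=\xi_j$. Formula (7) applies also to $\rho=-1$, because $\sigma\Gamma(\sigma)=\Gamma(\sigma+1)$. It gives
$$e^{n\xi_j/w}(h^{\star\rho},\mathcal V)\to C_j\,\xi_j^\rho,\qquad e^{n\xi_j/w}(\eta,\mathcal V)\to0,$$
with $C_j\ne0$ independent of $a$. This is the required limit.

**Spinor bundles.** The integrand decays exponentially on vertical lines. The poles of $\psi_0$ and $\psi_1$ in $\mathrm{Re}\,\sigma\le0$ are cancelled by $1/\Gamma(2\sigma)$. So $R_\rho$ is the integral over $\mathrm{Re}\,\sigma=3/4$, which is $O(w^{\rho+3n/4})$, minus at most one extra residue. The extra pole is at $\sigma=\frac12$ for $\psi_0$, and at $\sigma=0$ for $\psi_1$ when $\rho=-1$.

Use the identities
$$\Gamma(\tfrac12+\alpha)\Gamma(\tfrac12-\alpha)\cos\pi\alpha=\pi,\qquad \alpha\,\Gamma(\alpha)\Gamma(-\alpha)\sin\pi\alpha=-\pi .$$
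They give
$$R_\rho[\psi_0]=-\mathbf i\,C\,(2\pi)^r(w/2)^\rho\,w^{n/2}+O(w^{\rho+3n/4}),$$
where $C=1$ for even $n$ and $C=\sqrt\pi$ for odd $n$. They also give
$$\alpha_1\cdots\alpha_{r+1}\,R_{-1}[\psi_1]=\pm2(2\pi\mathbf i)^r\,w^{-1}+O(w^{3n/4-1}).$$
The error terms are uniform near $a=0$.

Hence $\mathcal V$ has a limit independent of $a$. The limit pairs to zero with $h^{\star\rho}$ for $\rho>0$, and to a nonzero number with $1$. This settles odd $n$.

For even $n$, the limit pairs to $-\mathbf i/2$ with $1$ and to $\pm\mathbf i^r$ with $\eta$, with opposite signs for the two bundles. The ratios are $\pm2\mathbf i^{r+1}$, which are the values of $\eta$ on the last two idempotents. ∎

**Proof of Theorem A.** All the varieties involved have convergent quantum cohomology [LLYZ].

A type A flag manifold is a tower of Grassmann bundles, so Theorem B applies inductively. At each step, the collections $(B_{ij})_j$ are mutations of Kapranov's collection on the base. The resulting collection is therefore a mutation of Kapranov's collection on the total space.

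The symplectic flag manifolds in (2) are towers of the bundles $\mathbb P(U^\perp/U)$.

The orthogonal ones are towers of quadric bundles. For fibres of dimension at least three, repeat the proof of Theorem B with Proposition 6. A step with fibre $Q^1$ or $Q^2$ consists of one or two homogeneous $\mathbb P^1$-fibrations. Each of these is a projectivized vector bundle, since it carries a line bundle of fibre degree one.

Finally, $G_2/B$ is such a $\mathbb P^1$-bundle over $Q^5$. ∎

## 7. All Lie types: proof of Theorem C

Let $F$ be a complete flag variety of dimension $n$. Rietsch [R] extended the Joe–Kim mirror to all types. Her mirror is a family of smooth affine varieties $M_t$, depending on $e^t$, with a function $f_t$ and a map $\mathrm{wt}$ to the dual torus. We use three results, which extend from simple groups to products.

**(M1)** [C1, Theorem 1.2]. The small quantum D-module of $F$ is isomorphic, compatibly with gradings, to the Brieskorn lattice of $(M_t,f_t)$, that is, its top twisted de Rham cohomology.

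**(M2)** [C2]. For real $t$, the Schubert coordinates of the equivariant flat section of $\mathcal O$ are
$$\mathrm{const}\cdot w^{-n/2}\int_{M_t^{>0}}e^{-f_t/w}\,\mathrm{wt}^{\lambda/w}\,\theta_v ,$$
where the $\theta_v$ are regular forms, polynomial in $(w,\lambda)$. On $M_t^{>0}\cong\mathbb R_{>0}^n$, the function $f_t$ is a Laurent polynomial with positive coefficients.

At $t=0$, and hence for real $t$ near $0$, this function has a unique critical point $x_t$, which is a nondegenerate minimum. The critical value is the Perron–Frobenius eigenvalue $p_0$ of $c_1\star_t$. This eigenvalue is simple and has strictly largest real part. Its character is positive on the Schubert classes.

**(M3)** [Ko]. The spectrum of the small quantum ring over the torus of parameters $e^t$ is reduced and irreducible.

The ring is generated by divisors, and the differential $dp_a$ gives the values of the $a$-th character on divisors. So (M3) implies that the eigenvalues $p_a$ are distinct for generic $t$.

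**Proposition 7.** *Theorem C holds for $F=G/B$.*

*Proof.* Choose a dense Zariski open set $T^\circ$ of parameters, stable under the grading action, over which the $p_a$ are distinct and the groups
$$H_n(M_t,\{\mathrm{Re}(f_t/z)\gg0\};\mathbb Z)$$
form a local system. By (M1), oscillatory integrals map these groups to the space of flat sections, which is $K(F)_{\mathbb C}$.

The period pairing is perfect [HR], so the image is a lattice $\Lambda$ with $\Lambda\otimes\mathbb C\cong K(F)_{\mathbb C}$. The lattice is constant on the connected preimage of $T^\circ$ in $H^2(F)$. By (1), it is stable under tensoring with line bundles.

Fix $t$ and a generic phase $\phi$. The map $f_t$ is a locally trivial fibration away from finitely many values $c$. Hence $\Lambda$ is generated by classes, each of which can be represented over an arbitrarily thin neighbourhood of one half-line $c+\mathbb R_{\ge0}e^{\mathbf i\phi}$. On each ray with $|\arg z-\phi|<\pi/2$, the flat section of such a class is $O(e^{-\mathrm{Re}(c/z)+\epsilon/|z|})$ for every $\epsilon>0$.

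Expand this class in the asymptotic basis. If $A_a$ occurs, then $\mathrm{Re}((p_a-c)/z)\ge0$ on all these rays. So $p_a$ lies on the half-line, and $p_a=c$ because $\phi$ is generic. It follows that
$$\Lambda=\bigoplus_a\mathbb Z\,k_aA_a\qquad\text{for some }k_a\in\mathbb C^\times .$$

Fix a generic ray in the half-plane. Then $\mathbb Zk_a$ is the set of limits of $e^{p_a/z}(Z(A),\Psi_a)$, taken over those $A\in\Lambda$ for which $e^{p_a/z}Z(A)$ is bounded on the ray. Nearby phases share such a ray, so $k_a^2$ does not depend on $\phi$.

The number $k_a^2$ is also locally constant in $t$. It is thus a locally constant function on the spectral cover of $T^\circ$, which is connected by (M3). After rescaling $\Lambda$, we may therefore assume that $\Lambda=\bigoplus\mathbb ZA_a$ for every generic phase. Comparing $\phi$ with $\phi-\pi$ shows that $\Lambda$ is self-dual under $\chi$.

For generic real $t$ near $0$, (M2) and Laplace's method show that $[\mathcal O]$ is a multiple of the asymptotic class of $p_0$ for phases near $0$. The multiple is $\pm1$, because $\chi(\mathcal O,\mathcal O)=1$. So $\Lambda$ contains all line bundles.

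Line bundles generate $K(G/B)$, so $K(G/B)\subset\Lambda$. Both lattices are self-dual under $\chi$, and hence they are equal. Mutations carry the conclusion to all other points and phases. ∎

**Proof of Theorem C.** Let $\pi:Y=G/B\to X=G/P$. The fibre $F$ is the complete flag variety of the adjoint group $G_F$ of the Levi factor. Choose a real $t$ near $0$ with distinct $p_i$. We construct stationary classes.

*The class $\mathcal O_Y$ is stationary at the Perron–Frobenius index $0$.* Put $\lambda=wa$ in (M2). By Laplace's method, $e^{p_0/w}\mathcal V_{\mathcal O}$ converges, uniformly near $a=0$, to $\mathrm{wt}(x_t)^a$ times its limit at $a=0$. That limit is a nonzero multiple of $\Psi^F_0$.

The coordinates of $\mathcal V_{\mathcal O}$ in a $G_F$-equivariant basis are invariant under the Weyl group. So the linear function $a\mapsto a\cdot\log\mathrm{wt}(x_t)$ is invariant, and therefore zero. This gives the required limit with $\delta=0$.

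It remains to see that $\omega_0=1$. Every class in $\pi_1(G_F)$ is represented by a cocharacter that pairs with each root to $-1$, $0$ or $1$. The adjoint bundle of the corresponding bundle on $\mathbb P^1$ has $H^1=0$, and its pull-back surjects onto the vertical tangent bundle. So all stable sections are unobstructed, and $S_d$ is a nonnegative combination of Schubert classes. By (M2), the root of unity $\omega_0(d)$ is nonnegative. Hence it equals $1$.

*Stationary complex classes exist at the other indices.* Since $H^2_{G_F}(\mathrm{pt})=0$, the sections $\mathcal V_E$ are exactly the solutions of an equation
$$\partial_x\mathcal V=\big(-c_1(F)\star_t+\,x^{-1}\mu_F+O(x^{-2})\big)\mathcal V,\qquad x=1/w .$$
The $p_i$ are distinct, and $\mu_F$ has zero diagonal in the basis $\Psi^F_i$. A gauge transformation $1+x^{-1}C$ therefore removes the middle term and leaves an integrable perturbation of a constant diagonal system.

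Choose $\delta_i$ with $\omega_i(d)=e^{2\pi\mathbf i\delta_i\cdot d}$, which is possible because $H_2(X,\mathbb Z)$ is free. Levinson's theorem gives a solution asymptotic to $e^{-p_ix}\,e^{-2\pi\mathbf i\delta_i}\otimes\Psi^F_i$. It equals $\mathcal V_{E_i}$ for some $E_i\in K(Y)_{\mathbb C}$.

*Descent.* The remaining hypotheses of Theorem 4 hold by [LLYZ]. Apply it with $E_0=\mathcal O_Y$, taking $(B_{ij})_j$ to be the asymptotic basis of $X$ at $\tau_i$. Since $p_0$ has strictly largest real part, the classes $\pi^*B_{0j}$ span the initial steps of the growth flag of $Y$.

The map $\pi^*$ preserves $\chi$. By Lemma 1(a), the classes $\pi^*B_{0j}$ are asymptotic classes of $Y$ up to sign, so they are integral by Proposition 7. Hence $B_{0j}=\pi_*\pi^*B_{0j}$ lies in $K(X)$. The Gram matrix of these classes has determinant one, so they form a $\mathbb Z$-basis of $K(X)$. Mutations carry the conclusion to every other point and phase. ∎

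## References

- [B] K. Behrend, *The product formula for Gromov–Witten invariants*, J. Algebraic Geom. 8 (1999).
- [C1] C. H. Chow, *The $D_\hbar$-module mirror conjecture for flag varieties*, arXiv:2311.15523.
- [C2] C. H. Chow, *Gamma conjecture I for flag varieties*, arXiv:2501.13221.
- [CDG] G. Cotti, B. Dubrovin, D. Guzzetti, *Helix structures in quantum cohomology of Fano varieties*, arXiv:1811.09235.
- [CV] G. Cotti, A. Varchenko, *On the Satake correspondence for the equivariant quantum differential equations and qKZ difference equations of Grassmannians*, preprint (2024).
- [D] B. Dubrovin, *Geometry and analytic theory of Frobenius manifolds*, Proc. ICM 1998.
- [FZ] B. Fang, P. Zhou, *Gamma II for toric varieties from integrals on T-dual branes and homological mirror symmetry*, preprint (2019).
- [GGI] S. Galkin, V. Golyshev, H. Iritani, *Gamma classes and quantum cohomology of Fano manifolds: Gamma conjectures*, Duke Math. J. 165 (2016).
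- [Gi] A. Givental, *Equivariant Gromov–Witten invariants*, IMRN (1996).
- [HK] X. Hu, H.-Z. Ke, *Gamma conjecture II for quadrics*, Adv. Math. (2023).
- [HKLSo] J. Hu, H.-Z. Ke, C. Li, J. Song, *Gamma conjectures for Milnor hypersurfaces*, arXiv:2610.31150.
- [HKLSu] J. Hu, H.-Z. Ke, C. Li, Z. Su, *Gamma conjecture II via global Gamma-I*, arXiv:2606.07418.
- [HR] M. Hien, C. Roucairol, *Integral representations for solutions of exponential Gauss–Manin systems*, Bull. Soc. Math. France 136 (2008).
- [Hy] C. Hyvrier, *A product formula for Gromov–Witten invariants*, J. Symplectic Geom. 10 (2012).
- [I1] H. Iritani, *Convergence of quantum cohomology by quantum Lefschetz*, J. Reine Angew. Math. 610 (2007).
- [I2] H. Iritani, *An integral structure in quantum cohomology and mirror symmetry for toric orbifolds*, Adv. Math. 222 (2009).
- [IK] H. Iritani, Y. Koto, *Quantum cohomology of projective bundles*, arXiv:2307.03696.
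- [JK] D. Joe, B. Kim, *Equivariant mirrors and the Virasoro conjecture for flag manifolds*, IMRN (2003).
- [Ka] M. Kapranov, *On the derived categories of coherent sheaves on some homogeneous spaces*, Invent. Math. 92 (1988).
- [Ko] B. Kostant, *Flag manifold quantum cohomology, the Toda lattice, and the representation with highest weight $\rho$*, Selecta Math. 2 (1996).
- [LL] N. C. Leung, C. Li, *Functorial relationships between $QH^*(G/B)$ and $QH^*(G/P)$*, J. Differential Geom. 86 (2010).
- [LLYZ] C. Li, Z. Liu, T. Y. Yu, C. Zhang, *Convergence and semisimplicity of big quantum cohomology of flag varieties*, arXiv:2610.28418.
- [Lu] Y. Luke, *The Special Functions and Their Approximations*, Vol. I, Academic Press, 1969.
- [Ma] C. Manolache, *Virtual pull-backs*, J. Algebraic Geom. 21 (2012).
- [Mi] L. Mihalcea, *Equivariant quantum Schubert calculus*, Adv. Math. 203 (2006).
- [MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., AMS, 2012.
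- [Q] *Gamma conjecture II and explicit Stokes data for a quadric projective bundle*, arXiv:2610.13331.
- [R] K. Rietsch, *A mirror symmetric construction of $qH_T^*(G/P)_{(q)}$*, Adv. Math. 217 (2008).
- [Sa] A. Samokhin, *Some remarks on the derived categories of coherent sheaves on homogeneous spaces*, J. London Math. Soc. 76 (2007).
- [Se] P. Seidel, *$\pi_1$ of symplectic automorphism groups and invertibles in quantum homology rings*, GAFA 7 (1997).
- [SS] Y. Shen, M. Shoemaker, *Quantum spectrum and Gamma structure for standard flips*, arXiv:2502.08762.
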